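\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\bG}{\mathbf G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}

\begin{document}

\title[Uniformization of OC manifolds]{Uniformization of compact octonionic contact manifolds and the OC positive mass conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every connected compact octonionic contact (OC) manifold is the quotient of the domain of discontinuity of a geometrically finite subgroup of ${\rm F}_{4(-20)}$. No assumption is made on the curvature. The same holds, with ${\rm PSp}(m,1)$, for spherical quaternionic contact manifolds of dimension $4m-1\geq7$. In both geometries we deduce the positive mass conjecture of Shi and Wang, determine the sign of the Yamabe invariant from the holonomy group, and show that the Yamabe invariant is attained.
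\end{abstract}
\keywords{octonionic contact manifolds; spherical qc manifolds; uniformization; positive mass; pluriharmonic functions; geometrically finite groups}
\maketitle

\section{Introduction}

An \emph{octonionic contact} (OC) manifold, in the sense of Biquard \cite{Biq}, is a $15$-dimensional manifold with a distribution of codimension $7$ and a Carnot-Carath\'eodory metric $g$ modelled on the octonionic Heisenberg group. Such a structure is locally conformally flat. Its conformal class amounts to an atlas with values in $S^{15}=\partial H^2_{\mathbb O}$ and transition maps in ${\rm F}_{4(-20)}$ \cite{Biq,SW}. Likewise, a \emph{spherical quaternionic contact} (qc) manifold has an atlas with values in $S^{4m-1}=\partial H^m_{\mathbb H}$, $m\geq2$, and transition maps in ${\rm PSp}(m,1)$. We treat both cases together. We write $X$ for the hyperbolic space, with curvature in $[-4,-1]$, $S$ for its boundary, $\bG$ for its isometry group, and $(\mathscr H,g_0)$ for the corresponding Heisenberg group. The homogeneous dimension is $Q=22$ or $Q=4m+2$.

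Shi and Wang \cite{SW,SWqc} studied the Yamabe operator $L_g=b_Q\Delta_g+s_g$ of these manifolds. Here $\Delta_g$ is the nonnegative SubLaplacian, $s_g$ is the scalar curvature and $b_Q>0$ is a constant. It satisfies
\begin{equation}\label{cov}
L_{\tilde g}f=\phi^{-\frac{Q+2}{Q-2}}L_g(\phi f),\qquad \tilde g=\phi^{\frac4{Q-2}}g .
\end{equation}
A connected compact manifold is of exactly one of three types, \emph{scalar positive}, \emph{vanishing} or \emph{negative}, according to the sign that $s_{\tilde g}$ can have everywhere. For a discrete group $\Gamma\subset\bG$, let $\Lambda(\Gamma)$ be its limit set, let $\Omega(\Gamma)=S\setminus\Lambda(\Gamma)$, and let $\delta(\Gamma)\geq0$ be the exponent of convergence of the Poincar\'e series $\sum_\gamma e^{-s\dist(0,\gamma0)}$. For convex cocompact $\Gamma\subset{\rm F}_{4(-20)}$, it is shown in \cite[Theorem 1.3]{SW} that the type of $\Omega(\Gamma)/\Gamma$ is given by the sign of $10-\delta(\Gamma)$. This leaves open which compact manifolds come from discrete groups. Our main result is that they all do.

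\begin{thm}\label{main}
Let $M$ be a connected compact OC manifold, or a connected compact spherical qc manifold of dimension at least $7$. Then its holonomy group $\Gamma\subset\bG$ is discrete, $\Omega(\Gamma)$ is connected, $\Gamma$ acts freely on it, and the developing map induces a conformal equivalence
\[
M\cong\Omega(\Gamma)/\Gamma .
\]
The group $\Gamma$ is geometrically finite, and all its cusps have full rank. In the OC case $\Omega(\Gamma)$ is simply connected, so that $\Gamma\cong\pi_1(M)$.
\end{thm}

A cusp has \emph{full rank} if the stabilizer of its parabolic point $p$ acts cocompactly on $S\setminus\{p\}$. Such cusps do occur, as the compact quotients of $\mathscr H$ show.

The closest earlier results assume a sign for the curvature. Schoen and Yau \cite{SY} proved a uniformization theorem for locally conformally flat manifolds of nonnegative scalar curvature; see \cite{Iz,CQY} for finiteness properties of the resulting groups. Cheng, Chiu and Yang \cite{CCY} treated scalar positive spherical CR manifolds of dimension at least $7$, and of dimension $5$ under a further hypothesis (see the survey \cite{Cheng}). In those two geometries the curvature assumption cannot be dropped: fibrewise cyclic covers of the circle bundles $\Omega(\Gamma)/\Gamma$ over hyperbolic surfaces are not uniformizable. For all rank one boundaries, Alexandre \cite{Alex} showed that the developing map of a closed manifold is a covering of its image if it is not surjective.

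Theorem \ref{main} allows us to extend the criterion of Shi and Wang, which in conformal geometry is due to Nayatani \cite{Nay}, to every compact manifold. Put $\delta_0=(Q-2)/2$, so that $\delta_0=10$ in the OC case.

\begin{thm}\label{sign}
Let $M$ and $\Gamma$ be as in Theorem \ref{main}. Then $M$ is scalar positive if and only if $\delta(\Gamma)<\delta_0$. It is scalar vanishing if and only if $\delta(\Gamma)=\delta_0$ or $\Lambda(\Gamma)$ is a point. In all other cases it is scalar negative. If $\delta(\Gamma)\leq\delta_0$, then $\Gamma$ is convex cocompact.
\end{thm}

Suppose that $M$ is scalar positive, and let $G_g$ be the Green function of $L_g$. In a chart where $g=\phi^{4/(Q-2)}g_0$, its singular part is
\begin{equation}\label{sing}
\rho_g(\xi,\eta)=C_Q\,\phi(\xi)^{-1}\phi(\eta)^{-1}\|\xi^{-1}\eta\|^{2-Q},\qquad C_Q>0 .
\end{equation}
Set $\mathcal A_g(\xi)=\lim_{\eta\to\xi}|G_g(\xi,\eta)-\rho_g(\xi,\eta)|^{1/(Q-2)}$. The tensor $can(g)=\mathcal A_g^2g$ depends only on the conformal class \cite{SW,SWqc}. The next theorem proves the OC positive mass conjecture of \cite{SW} and its spherical qc counterpart in \cite{SWqc}.

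\begin{thm}\label{mass}
Let $(M,g)$ be as in Theorem \ref{main} and scalar positive. Around each $\xi\in M$ there is a conformal chart $C_\xi$ into $\mathscr H\cup\{\infty\}$, with $C_\xi(\xi)=\infty$, in which $G_g(\xi,\cdot)^{4/(Q-2)}g=h^{4/(Q-2)}g_0$ and
\[
h(\eta)=1+A_g(\xi)\|\eta\|^{2-Q}+O(\|\eta\|^{1-Q}),\qquad A_g(\xi)=C_Q\,\mathcal A_g(\xi)^{Q-2}.
\]
If $M$ is conformally equivalent to the standard sphere, then $A_g\equiv0$. Otherwise $A_g>0$ everywhere, and $can(g)$ is a Carnot-Carath\'eodory metric.
\end{thm}

The Yamabe invariant $\lambda(M)$ is the infimum of $\int_MuL_gu\,{\rm d}V_g$ over functions with $\|u\|_{2Q/(Q-2)}=1$. On the sphere it is attained by constants \cite{IMV,CLZ}; see \cite{Lin,Yang} for recent classification results on $\mathscr H$.

\begin{cor}\label{yam}
If $M$ is as in Theorem \ref{main} and is not conformally equivalent to the standard sphere, then $\lambda(M)<\lambda(S)$, and $\lambda(M)$ is attained by a smooth positive function.
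\end{cor}

We prove Theorem \ref{main} by attaching a hyperbolic end to $M$ and filling it in. The model for this step is the filling of pseudoconcave complex manifolds by Rossi \cite{Rossi} and Andreotti-Siu \cite{AS}. Holomorphic functions are replaced by the kernel of the quaternionic or octonionic Hessian of Alesker \cite{Al1,Al2} (see also \cite{Wang}). In Section 3 we construct enough such functions on a shell in the end. Their simultaneous analytic continuation is an orbifold, which may be incomplete. The main estimate, in Section 4, produces a function of finite energy on this orbifold that blows up like a power of the distance to its metric boundary. It rests on a Bochner formula whose curvature term is positive over $\mathbb H$ and $\mathbb O$, and vanishes over $\mathbb C$. In Section 5 we deduce that almost every disc can be lifted to the filling, so that the developing map is injective. Section 6 contains the applications.

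\section{Preliminaries on hyperbolic spaces, pluriharmonic functions and hyperbolic ends}

\subsection{The ball model}
Let $\K=\mathbb H$ or $\mathbb O$ and $X=H^m_\K$, where $m=2$ if $\K=\mathbb O$. Put
\[
k=\dim_\R\K\in\{4,8\},\qquad n=km,\qquad \kappa=n-k .
\]
We realize $X$ as the unit ball of $\K^m=\R^n$. A \emph{line} is a real subspace $x\mathbb H\subset\mathbb H^m$ with $x\neq0$, or one of the subspaces $\{(x,\alpha x):x\in\mathbb O\}$, $0\times\mathbb O$ of $\mathbb O^2$. We use the following standard facts (cf. \cite[\S19]{Mostow}).

(i) Each $\xi\neq0$ lies in a unique line $L(\xi)$, and $L(\xi)^\perp$ is an orthogonal sum of lines. The stabilizer of $0$ in $\bG$ acts orthogonally, permutes the lines, and is transitive on ordered pairs of orthogonal lines. Thus lines are defined in each tangent space, and parallel transport preserves them. For a unit vector $\nu$, the operator $R(\cdot,\nu)\nu$ is $-{\rm Id}$ on $L(\nu)^\perp$.

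(ii) We have $|x|=\tanh\dist(0,x)$, and the metric $g_X$ is Euclidean to first order at $0$. For a line $L$ and $x_0\in X\cap L^\perp$, the set $X\cap(x_0+L)$ is totally geodesic, with metric $(1-|x_0|^2)(1-|x|^2)^{-2}|{\rm d}x|^2$. The tangent spaces of these sets are exactly the lines.

(iii) The quadratic forms $P_L(\xi)=|{\rm pr}_L\xi|^2$ span the same space $\mathcal E$ as the real components of the $\xi_i\bar\xi_j$. Each element of $\mathcal E$ restricts on each line to a multiple of the metric.

Until Section 6, $\Hess$ is the Riemannian Hessian, $\Delta=\tr\Hess$, and $\tr_V$ is the trace over a subspace $V$.

\subsection{Pluriharmonic functions}
We call a function $u$ \emph{pluriharmonic} if
\begin{equation}\label{ph}
\tr_L\Hess u=-k(k-2)u
\end{equation}
for every line $L$ in every tangent space. The complex-valued solutions form a sheaf $\cP$ on any manifold locally isometric to $X$. They are eigenfunctions of $\Delta$, hence real analytic. On $X\cap(x_0+L)$, the operator in (\ref{ph}) is the conformal Laplacian. So by (ii), $u$ is pluriharmonic if and only if $f=(1-|x|^2)^{-(k-2)/2}u$ solves the constant coefficient system
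\begin{equation}\label{flat}
P_L(\partial)f=0\quad\text{for all lines }L\subset\R^n .
\end{equation}
In a chart we identify $u$ with $f$.

By (iii), the complex characteristic variety of (\ref{flat}) is given by $\xi_i\bar\xi_j=0$ in $\K\otimes\mathbb C$. Its codimension is at least $3$. Indeed, for $\mathbb H$ it consists of the complex $2m\times2$ matrices of rank at most one, which have codimension $2m-1$. For $\mathbb O$, multiplication by a nonzero null element of $\mathbb O\otimes\mathbb C$ has a kernel of dimension $4$, so the variety has dimension $7+4$ and codimension $5$.

\subsection{A Bochner formula}
Let $\Pi$ be the orthogonal projection of symmetric $2$-tensors onto $\mathcal E$, for the Hilbert-Schmidt norm. The following is a scalar formula of the kind found by Corlette \cite{Cor2}.

\begin{prop}\label{boch}
Let $Y$ be an orbifold locally modelled on $(\bG,X)$, not necessarily complete. If $u\in W^{2,2}_{\rm loc}(Y)$ is real and ${\rm d}u$ has compact support, then
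\begin{equation}\label{B}
\int_Y\big((\Delta u)^2-k|\Pi\Hess u|^2\big)=(k-2)\kappa\int_Y|\nabla u|^2 .
\end{equation}
Moreover, for every line $L$ we have pointwise
\begin{equation}\label{pt}
(\Delta u)^2-k|\Pi\Hess u|^2\leq2\,\Delta u\cdot\tr_{L^\perp}\Hess u .
\end{equation}
\end{prop}

\begin{proof}
The operator $D=\Delta^2-k(\Pi\Hess)^*\Pi\Hess$ is $\bG$-invariant. Since $X$ has rank one, it is a polynomial in $\Delta$ \cite[Chapter II]{Hel}. By (iii), $\Pi(\xi\otimes\xi)=|\xi|^2P_{L(\xi)}/k$, so the symbol of order four vanishes. As $D1=0$, the operator $D$ is a multiple of $\Delta$. The pluriharmonic function $v=(1-|x|^2)^{(k-2)/2}$ satisfies $\Pi\Hess v=-(k-2)vg_X$ and $\Delta v=-n(k-2)v$. Hence $Dv=(k-n)(k-2)\Delta v$, and $D=-(k-2)\kappa\Delta$.

Integration by parts gives the polarized form of (\ref{B}) whenever one of the two functions has compact support. Apply it to $u$ and $\chi u$, where the cutoff $\chi$ is $1$ near the support of ${\rm d}u$. This proves (\ref{B}).

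Finally, put $h=\tr_{L^\perp}\Hess u$. Then $k|\Pi\Hess u|^2\geq\langle\Hess u,P_L\rangle^2=(\Delta u-h)^2$, which gives (\ref{pt}).
\end{proof}

\subsection{The hyperbolic end of $M$}
Let $M$ be as in Theorem \ref{main}. Let $\widehat M$ be its holonomy cover, with deck group $\Gamma$, and let ${\rm dev}:\widehat M\to S$ be the developing map. Since $X$ is contractible, there is a smooth equivariant map $o:\widehat M\to X$. Choose $\gamma_\xi\in\bG$ with $\gamma_\xi0=o(\xi)$, and put
\[
{\rm Dev}(\xi,\rho)=\gamma_\xi\big((1-\rho)\,\gamma_\xi^{-1}{\rm dev}(\xi)\big).
\]
This does not depend on the choice of $\gamma_\xi$. It is equivariant, and it is a local diffeomorphism into $\overline X$ for $0\leq\rho<\rho_0$, with $\rho_0$ small. So $M\times(0,\rho_0)$ is locally isometric to $X$.

Set $t=-\frac12\log\rho$. In a chart at the boundary, $t=\log\cosh\dist(0,x)+h(x)$, with $h$ smooth up to $S$. The hyperbolic gradient and Hessian of $h$ tend to zero at $S$, because the derivatives at $0$ of $\gamma\in\bG$ tend to zero as $\gamma0\to S$. Therefore, if $a$ is large, on $\{t\geq a-1\}$ we have
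\begin{equation}\label{t}
\tfrac12\leq|\nabla t|\leq2,\quad|\Hess t|\leq C,\quad\Delta t\geq1,\quad\Hess t>0\ \text{ on }\ker{\rm d}t .
\end{equation}
Fix such an $a$. For $s\geq a$ write $\Sigma_s=\{t=s\}$, $E_s=\{t>s\}$ and $\overline E_s=\{t\geq s\}$. The set $\overline E_s$ is complete. Integrating $v^2\Delta t$ by parts gives a boundary term of favourable sign, and so
\begin{equation}\label{poin}
\int_{E_s}v^2\leq16\int_{E_s}|\nabla v|^2,\qquad v\in W^{1,2}(E_s).
\end{equation}

\section{Extension and existence of pluriharmonic functions}

\subsection{Extension across a hypersurface}
We begin with a subharmonicity property of the type studied by Stein and Weiss \cite{StW}. Let $(e_i)$ be an orthonormal basis of $\K$. In this subsection $\|\cdot\|$ is the $L^2$ norm on the unit sphere of $\K$.

\begin{lem}\label{kato}
Let $h(x,y)$ be a smooth real function, for $x\in\K$ and $y$ in an open subset of $\K$. Suppose that $h$ is a homogeneous harmonic polynomial of degree $j\geq1$ in $x$, is harmonic in $y$, and satisfies
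\begin{equation}\label{mix}
\sum_i\partial_{(e_i,0)}\partial_{(0,\alpha e_i)}h=0\quad\text{for all }\alpha\in\K .
\end{equation}
Then $\|h(\cdot,y)\|^{p_j}$ is subharmonic in $y$, where $p_j=\frac{k-2}{j+k-2}$.
\end{lem}

\begin{proof}
Let $\epsilon_0,\dots,\epsilon_{k-1}$ be any orthonormal basis of $\K$. Let $h_l$ be the derivative of $h$ in $y$ along $\epsilon_l$, and let $\nabla h_l\in\K$ be its gradient in $x$. Then (\ref{mix}) reads $\sum_l\epsilon_l\overline{\nabla h_l}=0$. If $P$ is harmonic of degree $j$ and $\Psi$ is a homogeneous polynomial of degree $j-1$, the divergence theorem gives
\[
\int_{|x|=1}(\partial_iP)\Psi=(2j+k-2)\int_{|x|=1}Px_i\Psi .
\]
Pair our equation with $\epsilon_0\overline{\nabla h_0}$ and integrate. We get
\[
\sum_l\int_{|x|=1}h_lc_l=0,\qquad c_l=\langle\epsilon_l\bar x,\epsilon_0\overline{\nabla h_0}\rangle .
\]
Here $c_0=jh_0$. Also $\sum_lc_l^2=|\nabla h_0|^2$ on the sphere, since the $\epsilon_l\bar x$ are orthonormal. Thus $\sum_{l\geq1}\|c_l\|^2=j(j+k-2)\|h_0\|^2$. By the Cauchy-Schwarz inequality, $j\|h_0\|^2\leq(j+k-2)\sum_{l\geq1}\|h_l\|^2$, that is,
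\[
(2-p_j)\|h_0\|^2\leq\sum_l\|h_l\|^2 .
\]
Since $\epsilon_0$ is arbitrary, $(2-p_j)\big|\nabla_y\|h\|\big|^2\leq\sum_l\|h_l\|^2$ where $\|h\|\neq0$. The lemma follows from the identity
\[
\Delta_y\|h\|^p=p\|h\|^{p-2}\Big(\sum_l\|h_l\|^2-(2-p)\big|\nabla_y\|h\|\big|^2\Big).\qedhere
\]
\end{proof}

\begin{prop}\label{ext}
Let $r$ be a smooth function on a neighborhood $U$ of $z\in X$. Suppose that $r(z)=0$, that $\nu=\nabla r(z)$ is a unit vector, and that $\tr_{L(\nu)^\perp}\Hess r(z)>0$. Then there is a ball $B_0$ centered at $z$ with the following property. For each pluriharmonic function on $U\cap\{r>0\}$, there is a pluriharmonic function on $B_0$ that agrees with it near the points $\exp_z(s\nu)\in B_0$, $s>0$.
\end{prop}

\begin{proof}
Take $z=0$, and let $f$ be a real solution of (\ref{flat}) on $U\cap\{r>0\}$. There is a line $L'\perp L(\nu)$ with $\tr_{L'}\Hess r(0)>0$. By (i), we may take $L(\nu)$ and $L'$ to be the first two coordinate lines. Write points as $(x,y,v)\in\K\times\K\times\K^{m-2}$. Near $0$,
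\[
r\geq\langle x,\nu\rangle+q(y)-C(|x|^2+|v|^2),
\]
where $q$ is a quadratic form of positive trace. Fix a small $\sigma\in(0,1/(2C))$ and put $R^2=\sigma^2+2\sigma(q(y)-C|v|^2)$. For small $(y,v)$, the condition $|x-\sigma\nu|<R(y,v)$ implies $r>0$. Moreover $\Delta_yR^{2-k}(0,0)<0$. So for some small $\tau>0$, the mean of $R(y,0)^{2-k}$ over $|y|=\tau$ is less than $\sigma^{2-k}$.

Expand $f(\sigma\nu+x,y,v)=\sum_jf_j(x,y,v)$ in homogeneous harmonic polynomials of $x$. Each $f_j$ is harmonic in $y$ and in $v$. The equations (\ref{flat}) for the lines $\{(x,\alpha x,0)\}$ give (\ref{mix}) for $f$, and hence for each $f_j$. For $\vartheta<1$ we have $\|f_j(\cdot,y,v)\|\leq C_{\vartheta,f}(\vartheta R(y,v))^{-j}$, uniformly for $|y|\leq\tau$ and small $v$. By Lemma \ref{kato}, $\|f_j\|^{p_j}$ is at most the Poisson integral over $|y|=\tau$ of $C_{\vartheta,f}^{p_j}(\vartheta R)^{-jp_j}$.

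Now $p_j\to0$ and $jp_j\to k-2$. Taking $\vartheta$ close to $1$, we find $\sigma'>\sigma$ and a neighborhood $V$ of $(0,0)$, both independent of $f$, such that
\[
\limsup_{j\to\infty}\ \sup_{(y,v)\in V}\|f_j(\cdot,y,v)\|^{1/j}\leq1/\sigma' .
\]
The series therefore extends $f$ to a harmonic function on $\{|x-\sigma\nu|<\sigma'\}\times V$, which is a neighborhood of $0$. The extension solves (\ref{flat}) by analyticity.
\end{proof}

\subsection{Finite dimensionality of the first cohomology}
Let $\cR=\mathbb C[\partial_1,\dots,\partial_n]$, and let $\cB$ be the flabby sheaf of hyperfunctions on $\R^n$. For compact $K$, the space $\cB_K$ of hyperfunctions supported in $K$ is the dual of the space $\mathscr A(K)$ of analytic germs along $K$. We use the fundamental principle of Ehrenpreis, Malgrange and Palamodov in the following form \cite{Kom1,Kom2}.

\smallskip
{\it If $U$ is open and convex and $K$ is compact and convex, then $\cB(U)$ and $\mathscr A(K)$ are injective $\cR$-modules. For any constant coefficient system, the exponential polynomial solutions are dense among the solutions with components in $\mathscr A(K)$.}

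\begin{lem}\label{loc}
Let $\cP$ be the solution sheaf of (\ref{flat}) on $\R^n$, and let $U$ be open and convex. Then $H^j(U,\cP)=0$ for $j\geq1$. If $K_2\subset K_1$ are compact convex sets with $K_1\cap U=K_1\setminus K_2$, then $H^1(U\setminus K_1,\cP)=0$.
\end{lem}

\begin{proof}
Let $\cM$ be the quotient of $\cR$ by the ideal generated by the $P_L(\partial)$. Hyperfunction solutions of (\ref{flat}) are analytic. So applying $\Hom_\cR(\cdot,\cB)$ to a free resolution of $\cM$ gives a flabby resolution of $\cP$. This proves the first assertion, and shows that
\[
H^1(U\setminus K_1,\cP)\cong H^2_{K_1\setminus K_2}(\R^n,\cP)\cong\Ext^2_\cR(\cM,\cB_{K_1}/\cB_{K_2}).
\]

We claim that $\cB_{K_1}/\cB_{K_2}$ is flat. Let $N$ be a finitely generated module, and let $\partial_i$ act on $\mathscr A(K)$ by its transpose $-\partial_i$. Applying $\Hom_\cR(\cdot,\mathscr A(K))$ to a free resolution of $N$ gives a complex of (DFS) spaces that is exact in positive degrees. By duality, ${\rm Tor}_1(N,\cB_K)=0$, and $N\otimes\cB_K$ is the dual of $\Hom_\cR(N,\mathscr A(K))$. The density statement then shows that $N\otimes\cB_{K_2}\to N\otimes\cB_{K_1}$ is injective. Hence ${\rm Tor}_1(N,\cB_{K_1}/\cB_{K_2})=0$, as claimed.

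Our group is therefore $\Ext^2_\cR(\cM,\cR)\otimes(\cB_{K_1}/\cB_{K_2})$. The first factor vanishes, because the support of $\cM$ has codimension at least $3$.
\end{proof}

The next proof is the bump method of Andreotti and Grauert \cite{AG}. See \cite{Kawai} for related finiteness theorems.

\begin{prop}\label{fin}
For every $b>a$, the shell $W=\{a<t<b\}$ satisfies $\dim H^1(W,\cP)<\infty$.
\end{prop}

\begin{proof}
We first show that each $p\in\partial W$ has a small neighborhood $U$ such that
\begin{equation}\label{van}
H^1(U\cap\{a<t'<b\},\cP)=0\quad\text{for all $t'$ that are $C^2$-close to $t$.}
\end{equation}
Take a chart centered at $p$, with $\nabla t(p)$ in the direction of the last real coordinate $x_n$. By (\ref{t}) and (ii), for large $C$ the function $e^{Ct}$ has positive definite Euclidean Hessian on a small closed ball $B$ about $0$. The same then holds for $e^{Ct'}$. If $p\in\Sigma_b$, take $U={\rm int}\,B$; the set in (\ref{van}) is convex. If $p\in\Sigma_a$, then $B\cap\{t\leq a,\ x_n\geq0\}=\{0\}$. So for a small $\eta>0$ and all $t'$ close to $t$, the convex set $K_1=B\cap\{t'\leq a\}$ satisfies $K_1\cap\{x_n\geq-\eta\}\subset{\rm int}\,B$. Apply Lemma \ref{loc} with $U={\rm int}\,B\cap\{x_n>-\eta\}$ and $K_2=K_1\cap\{x_n\leq-\eta\}$.

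Cover $\partial W$ by such sets $U_1,\dots,U_N$. Choose $0\leq\chi_i\in C_0^\infty(U_i)$ with $\sum\chi_i>0$ on $\partial W$. For small $\varepsilon>0$ put $t_i=t+\varepsilon\sum_{l\leq i}\pm\chi_l$, with the sign $+$ near $\Sigma_a$ and $-$ near $\Sigma_b$. The sets $W_i=\{a<t_i<b\}$ increase, $W_0=W\Subset W_N$, and $W_i=W_{i-1}\cup(W_i\cap U_i)$. By (\ref{van}) and the Mayer-Vietoris sequence, $H^1(W_N,\cP)\to H^1(W,\cP)$ is surjective.

Let $\mathfrak U$ be a countable cover of $W_N$ by open sets that are convex in charts. It computes $H^1(W_N,\cP)$ by Lemma \ref{loc}. Let $\mathfrak V$ be a finite open cover of $W$ whose members are relatively compact in members of $\mathfrak U$. Since $\check H^1(\mathfrak V,\cP)$ injects into $H^1(W,\cP)$, these two groups are equal, and the map of Fr\'echet spaces
\[
Z^1(\mathfrak U,\cP)\oplus C^0(\mathfrak V,\cP)\longrightarrow Z^1(\mathfrak V,\cP)
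\]
is surjective. Its first component is compact, by interior elliptic estimates. By L. Schwartz's theorem on compact perturbations, the coboundaries have finite codimension.
\end{proof}

From now on fix $b>a$ and put $W=\{a<t<b\}$. We obtain peak functions by Grauert's argument \cite{Gr}.

\begin{cor}\label{peak}
For each $p\in\Sigma_b$ there is a function $f_p$, pluriharmonic near $\{a<t\leq b\}\setminus\{p\}$, such that $|f_p(x)|\to\infty$ as $x\to p$ in $W$.
\end{cor}

\begin{proof}
Take a chart centered at $p$. Let $\nu$ be the unit normal of $\Sigma_b$ at $p$, and let $\nu'\in L(\nu)$ be a unit vector orthogonal to $\nu$. Put $\zeta=\langle x,\nu\rangle+i\langle x,\nu'\rangle$. By (iii), each $\zeta^{-j}$ solves (\ref{flat}) where $\zeta\neq0$. By strict convexity, $0$ is the only zero of $\zeta$ in $B\cap\{t\leq b\}$, for a small closed ball $B$. Choose $b'>b$ so that $\zeta\neq0$ on $W^+\cap(B\setminus\frac12B)$, where $W^+=\{a<t<b'\}$.

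The functions $\zeta^{-j}$, $j\geq1$, are cocycles for the cover of $W^+$ by $W^+\cap{\rm int}\,B$ and $W^+\setminus\frac12B$. By Proposition \ref{fin}, some nontrivial finite linear combination $h$ of them is a coboundary. So $h=h_2-h_1$, with $h_1$ and $h_2$ pluriharmonic on the first and the second set. Glue $h+h_1$ and $h_2$.
\end{proof}

\section{The envelope of the shell and the energy estimate}

\subsection{The envelope}

\begin{lem}\label{sep}
There is $c\in(a,b)$ with the following property. Let $x,x'\in W'=\{c<t<b\}$, and let $\sigma$ be a germ of an isometry from $x$ to $x'$ such that $f_p\circ\sigma=f_p$ for all $p\in\Sigma_b$. Then $x=x'$ and $\sigma$ is the identity.
\end{lem}

\begin{proof}
Put $a'=(a+b)/2$. Let $\eta>0$ be smaller than $\dist(\Sigma_a,\Sigma_{a'})$ and than the injectivity radius on $\{a'\leq t\leq b\}$. Choose $c>a'$ so that each point of $W'$ has distance less than $\eta$ from $\Sigma_b$.

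For a unit vector $v$ at $x$, consider the geodesics with initial vectors $v$ and ${\rm d}\sigma(v)$, for times less than $\eta$. By analyticity, each $f_p$ takes the same values along both, until one of them reaches $\Sigma_b$. By Corollary \ref{peak}, the other then reaches $\Sigma_b$ at the same time and at the same point. In particular, $x$ and $x'$ have the same distance from $\Sigma_b$ and a common nearest point on it. Shortest geodesics are normal to $\Sigma_b$, so $x=x'$. The geodesics from $x$ that cross $\Sigma_b$ before time $\eta$ fill a nonempty open set of directions. For these, ${\rm d}\sigma(v)=v$ by the choice of $\eta$. Hence $\sigma$ is the identity.
\end{proof}

Consider families $(h_p)_{p\in\Sigma_b}$ of pluriharmonic functions defined on a common open subset of $X$. Let $\pi:\mathcal O\to X$ be the \'etal\'e space of germs of such families. It is Hausdorff by analyticity, and $\bG$ acts on it. In a chart of $W$, the family $(f_p)$ defines a section of $\mathcal O$. Let $\widehat Y$ be the component of $\mathcal O$ that contains this section, with the metric $\pi^*g_X$, and let $\Gamma_1\subset\bG$ be its stabilizer. Since $W$ is connected, we obtain a map
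\[
W\longrightarrow Y_1:=\widehat Y/\Gamma_1 .
\]
By Lemma \ref{sep}, this map is injective on $W'$, and the lift to $\widehat Y$ of a small ball in $W'$ is disjoint from its other $\Gamma_1$-translates. So $\Gamma_1$ is a discrete subgroup of the isometry group of $\widehat Y$. The isometry group of a connected Riemannian manifold acts properly, whether or not the manifold is complete. Hence $Y_1$ is an orbifold, and it contains $W'$ as an open subset.

The $f_p$ extend continuously to $Y_1$. By Corollary \ref{peak}, no sequence in $W'$ with $t\to b$ converges in $Y_1$. Therefore
\[
Y=Y_1\cup_{W'}E_c
\]
is a connected Hausdorff orbifold, with $Y\setminus\overline E_b=Y_1$. The inclusion $W'\subset E_c$ is a homotopy equivalence. So the covering of $W'$ contained in $\widehat Y$ extends over $E_c$, together with its equivariant local isometry to $X$. Thus $Y=\widetilde Y/\Gamma_1$, where $\widetilde Y\supset\widehat Y$ is a connected manifold with an equivariant local isometry $\pi:\widetilde Y\to X$. We regard functions on $Y$ as invariant functions on $\widetilde Y$.

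\subsection{The boundary distance}
For $y\in\widetilde Y$, let $d(y)$ be the supremum of the radii $r$ such that $\pi$ has a section through $y$ over the ball $B(\pi y,r)$. If $d$ is infinite somewhere, then $\pi$ is an isometry and $d\equiv\infty$. Otherwise $d$ is a positive $1$-Lipschitz function on $Y$. In either case, $d\geq d_0$ on $\overline E_b$ for some $d_0\in(0,1]$. The following is an analogue of Oka's lemma.

\begin{prop}\label{oka}
Suppose that $d$ is finite. Then $d$ is locally semiconcave. Let $d(y)\leq d_0/4$, and let $\varphi$ be a function with a second order Taylor expansion at $y$, such that $\varphi\leq d$ near $y$ and $\varphi(y)=d(y)$. Then $|\nabla\varphi(y)|=1$ and
\[
\tr_{L(\nabla\varphi)^\perp}\Hess\varphi(y)\leq\kappa\,d(y).
\]
\end{prop}

\begin{proof}
For any $y$, put $\ell=d(y)$, let $s$ be the section through $y$ over $B=B(\pi y,\ell)$, and identify $B$ with $s(B)$. There is a point $z\in\partial B$ such that $s$ extends to no ball centered at $z$. Otherwise the extensions would agree on overlaps, by convexity of balls, and give a section over a larger ball. For the same reason,
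\[
d\leq\dist(\cdot,z)\ \text{ on }B,\quad\text{with equality at }y .
\]
These upper barriers have locally uniformly bounded Hessians, so $d$ is locally semiconcave.

Now let $\varphi$ be as stated. At $y$ we have $\nabla\varphi=\nabla\dist(\cdot,z)$ and $\Hess\varphi\leq\Hess\dist(\cdot,z)$. After decreasing its Hessian by an arbitrarily small amount, we may assume that $\varphi$ is smooth and that this inequality is strict. Let $T$ be a small piece of the hypersurface $\{\varphi=\ell\}$ through $y$. The sections over the balls $B(y',\ell)$, $y'\in T$, agree at $y$, so they glue to a section over the union $O$ of these balls. On its image $d<3\ell<d_0$, so it takes values in $\widehat Y$. It is thus a family of pluriharmonic functions on $O$.

Let $x$ lie on the geodesic segment $(y,z]$. At $y$ we have $\Hess\dist(\cdot,x)\geq\Hess\dist(\cdot,z)>\Hess\varphi$, so $x$ is not a focal point of $T$. The hypersurfaces parallel to $T$ therefore define a smooth function $r$ near $[y,z]$, with $|\nabla r|=1$, $r=\ell$ on $T$ and $r(z)=0$. Near $z$, the set $\{r>0\}$ is contained in $O$.

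Put $H=L(\nabla r)^\perp$; it is parallel along the segment. If $\tr_H\Hess r(z)>0$, then Proposition \ref{ext} extends our whole family to a ball centered at $z$. This extends $s$, which is impossible. So $\tr_H\Hess r(z)\leq0$. By the Riccati equation and (i), $A=\Hess r$ satisfies
\[
\frac{\rm d}{{\rm d}r}\tr_HA=\kappa-\tr_H(A^2)\leq\kappa .
\]
Hence $\tr_H\Hess\varphi(y)=\tr_H\Hess r(y)\leq\kappa\ell$.
\end{proof}

\subsection{The energy estimate}
Put $w_0=(d_0/4)^{-1/2}$. Fix a smooth function $\theta:Y\to[0,1]$ that is $1$ on $Y_1$ and $0$ on $E_{b+1}$.

\begin{prop}\label{energy}
For $0<\varepsilon<d_0/8$ there are a function $u_\varepsilon\in W^{1,2}_{\rm loc}(Y)$ and a number $N_\varepsilon$, with $N_\varepsilon\to\infty$ as $\varepsilon\to0$, such that:

{\rm(1)} $0\leq u_\varepsilon\leq N_\varepsilon$, and $u_\varepsilon\geq d^{-1/2}-w_0$ on $\{d\geq2\varepsilon\}$;

{\rm(2)} $u_\varepsilon=N_\varepsilon$ on $Y_1$ outside a compact subset of $Y$;

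{\rm(3)} $\int_Y|\nabla u_\varepsilon|^2+\int_{E_b}u_\varepsilon^2\leq C$, with $C$ independent of $\varepsilon$.

\noindent The same holds, with $d\equiv\infty$ and $Y_1=Y\setminus\overline E_b$, if $Y$ is any quotient of $X$ by a discrete group that contains $E_c$ as an open subset.
\end{prop}

\begin{proof}
\emph{Step 1. The obstacle.} Multiply the length element of $Y$ by $\max(1,\varepsilon/d)$. Along a curve of finite length in the new metric, $d$ is bounded away from zero, so the curve converges. The new metric is therefore complete. Let $\beta$ be the distance from $\overline E_b$ in this metric. Since $\partial Y_1=\Sigma_b$ is compact, $\beta$ is proper on the closure $\overline Y_1$ of $Y_1$ in $Y$.

Average $\beta$ on $\widetilde Y$ against a smooth radial kernel of radius $\varepsilon/4$. This gives a smooth function $\tilde\beta$ on $\{d>\varepsilon/2\}\subset Y$ for which $\tilde\beta-\beta$, $\nabla\tilde\beta$ and $\Hess\tilde\beta$ are bounded. For small $\eta>0$, depending on $\varepsilon$, the function $d_1=e^{1-\eta\tilde\beta}$ satisfies
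\begin{equation}\label{d1}
\Hess d_1\leq d_1\,g_X,\qquad d_1\geq1\ \text{ on }\overline E_b .
\end{equation}
Choose a smooth function $F$ on $(0,\infty)$ that equals a constant $N$ on $(0,\varepsilon]$, equals $s^{-1/2}$ for $s\geq2\varepsilon$, and satisfies
\begin{equation}\label{F}
0<-sF'(s)\leq F(s)/2\qquad(s>\varepsilon).
\end{equation}
Put $w=F(\min(d,d_1))$, with $w=N$ where $d\leq\varepsilon$, and put $N_\varepsilon=N-w_0$. Then $w$ is locally semiconvex by Proposition \ref{oka}. Also $w<w_0$ on $\overline E_b$, and $\{w<N\}\cap\overline Y_1$ is relatively compact in $Y$.

\emph{Step 2. The obstacle problem.} Let $D$ be the union of $E_c$ and a relatively compact open neighborhood of the closure of $\{w<N\}\cap\overline Y_1$. Minimize $\int_Y|\nabla u|^2$ among the functions $u\in W^{1,2}_{\rm loc}(Y)$ with
\[
u\geq w-w_0,\qquad u=N_\varepsilon\ \text{ off }D,\qquad u\in L^2(E_b).
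\]
The function $(w-w_0)^+$ is admissible and has finite energy. By truncation and (\ref{poin}), there is a minimizer $u$ with $0\leq u\leq N_\varepsilon$. It equals $N_\varepsilon$ on $\{w=N\}$, which contains a neighborhood of $Y\setminus D$. So (1) and (2) hold for $u_\varepsilon=u$.

The distribution $\Delta w$ is locally bounded below. The Lewy-Stampacchia inequality for the obstacle problem \cite[Chapter 4]{Tro} then says that $-\Delta u$ is nonnegative and locally bounded. Hence $u\in W^{2,p}_{\rm loc}$ for all $p<\infty$, and $u$ has a second order Taylor expansion almost everywhere. Moreover $u$ is harmonic off the contact set $Z=\{u=w-w_0\}$. On $Z$ we have $w\geq w_0$. Thus $Z\subset Y_1$, and $\min(d,d_1)\leq d_0/4$ on $Z$.

We claim that almost everywhere
\begin{equation}\label{key}
(\Delta u)^2-k|\Pi\Hess u|^2\leq\kappa\,(u+w_0)(-\Delta u).
\end{equation}
This is clear where $\Delta u=0$, so it holds off $Z$ and almost everywhere on $\{w=N\}$. Let $y\in Z$ be a point with $w(y)<N$ at which $u$ has a second order expansion. The function $\varphi=F^{-1}(u+w_0)$ touches $d$ or $d_1$ from below at $y$. Let $L$ be a line containing $\nabla\varphi(y)$. By Proposition \ref{oka} or by (\ref{d1}), $\tr_{L^\perp}\Hess\varphi\leq\kappa\varphi$ at $y$. By (\ref{F}),
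\[
\tr_{L^\perp}\Hess u=F'(\varphi)\tr_{L^\perp}\Hess\varphi\geq-\frac\kappa2(u+w_0)
\]
at $y$. Since $\Delta u\leq0$, (\ref{key}) follows from (\ref{pt}).

\emph{Step 3. The estimate.} On $E_b$ the function $u$ is harmonic and square integrable, so it lies in $W^{2,2}(E_b)$. Cut it off by functions of $t$, using (\ref{t}). By (2), the resulting functions have compactly supported differentials. Passing to the limit, we obtain (\ref{B}) for $u$, and also $\int_Yu(-\Delta u)=\int_Y|\nabla u|^2$. Since $\theta=1$ on $Z$, we have $\int_Y(-\Delta u)=\int_Y\langle\nabla\theta,\nabla u\rangle$. Integrating (\ref{key}) now gives
\[
(k-2)\int_Y|\nabla u|^2\leq\int_Y|\nabla u|^2+w_0\int_Y\langle\nabla\theta,\nabla u\rangle .
\]
As $k\geq4$, this yields $\|\nabla u\|_2\leq w_0\|\nabla\theta\|_2$. Together with (\ref{poin}), it proves (3).

In the complete case $w=F(d_1)$, and the same proof applies without Proposition \ref{oka}.
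\end{proof}

\section{The uniformization theorem}

\subsection{Injectivity of the developing map}

\begin{prop}\label{inj}
The map $\pi:\widetilde Y\to X$ is injective.
\end{prop}

\begin{proof}
We may assume that $d$ is finite. Since $Y$ is connected, the $u_\varepsilon$ are bounded in $W^{1,2}_{\rm loc}(Y)$. A weak limit $u$ satisfies
\begin{equation}\label{u}
\int_Y|\nabla u|^2<\infty,\qquad u\geq d^{-1/2}-w_0\ \text{ almost everywhere.}
\end{equation}

Suppose that two distinct points $y_0,y_1$ have the same image $x_0$. A smooth path from $y_0$ to $y_1$ projects to a loop $\ell:[0,1]\to X$. For $q=(s,\tau)\in[0,1]^2$, put $\sigma(q)=\exp_{x_0}(s\exp_{x_0}^{-1}\ell(\tau))$. Thus $\sigma=x_0$ on three sides of the square. Let $h(q)\in\bG$ be the transvection from $x_0$ to $\sigma(q)$.

The manifold $P=\{(y,\gamma)\in\widetilde Y\times\bG:\pi y=\gamma x_0\}$ is locally identified with $\bG$, so it carries the bi-invariant Haar measure. The group $\Gamma_1$ acts freely and properly on $P$, and $P/\Gamma_1\to Y$ pushes this measure to a constant multiple of the volume. For $\gamma\in\bG$ near the identity, let $y_0(\gamma)$ be the point near $y_0$ over $\gamma x_0$. Choose an open neighborhood $\mathcal N$ of the identity with two properties. First, $\gamma\mapsto(y_0(\gamma),\gamma)$ maps $\mathcal N$ injectively to $P/\Gamma_1$. Second, for $\gamma\in\mathcal N$ the loop $\gamma\ell$ has a lift starting at $y_0(\gamma)$, and this lift is not closed.

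For $\gamma\in\mathcal N$, let $R_\gamma=[0,s(\gamma))\times[0,1]$ be the largest rectangle of this form on which $\gamma\sigma$ has a lift $\sigma_\gamma$ equal to $y_0(\gamma)$ on the side $s=0$. The function $s(\gamma)$ is positive and lower semicontinuous. The lift does not extend to the closed square, since it would then give a closed lift of $\gamma\ell$. It follows that $\inf_{R_\gamma}d\circ\sigma_\gamma=0$. As $d\circ\sigma_\gamma$ is Lipschitz, there is $q_\gamma\in\overline R_\gamma$ with $d(\sigma_\gamma(q))\leq C|q-q_\gamma|$. Hence
\begin{equation}\label{L4}
(d\circ\sigma_\gamma)^{-1/2}\notin L^4(R_\gamma)\quad\text{for every }\gamma\in\mathcal N .
\end{equation}

Fix $q$. The map $\gamma\mapsto(\sigma_\gamma(q),\gamma h(q))\in P$, defined where $q\in R_\gamma$, locally preserves the measure. It is also injective modulo $\Gamma_1$. Indeed, suppose that $\gamma_1\in\Gamma_1$ carries the image of $\gamma'$ to that of $\gamma$. Then $\gamma=\gamma_1\gamma'$, and the lifts $\sigma_\gamma$ and $\gamma_1\sigma_{\gamma'}$ of $\gamma\sigma$ agree at $q$. So they agree at $s=0$, and $\gamma=\gamma'$ by the choice of $\mathcal N$. Therefore
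\[
\int_{\mathcal N}\int_{R_\gamma}|\nabla u|^2(\sigma_\gamma(q))\,{\rm d}q\,{\rm d}\gamma\leq C\int_Y|\nabla u|^2<\infty .
\]
The map $(\gamma,q)\mapsto\sigma_\gamma(q)$ is a submersion, so the chain rule and the inequality in (\ref{u}) hold almost everywhere after composition with it. By Fubini's theorem, for almost every $\gamma$ the function $u\circ\sigma_\gamma$ has a square integrable weak gradient on $R_\gamma$ and dominates $(d\circ\sigma_\gamma)^{-1/2}-w_0$. By the Sobolev-Poincar\'e inequality on a rectangle, $u\circ\sigma_\gamma\in L^4(R_\gamma)$. This contradicts (\ref{L4}).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{inj}, $\widetilde Y$ is an open subset of $X$, and $\Gamma_1$ is discrete in $\bG$. A component of the preimage of $E_c$ in $\widetilde Y$ is the holonomy cover of $E_c$. Up to an element of $\bG$, its stabilizer is $\Gamma$, and the restriction of $\pi$ to it is ${\rm Dev}$. So $\Gamma$ is discrete, ${\rm Dev}$ is injective for $t>c$, and $E_c$ embeds in $X/\Gamma$.

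Then ${\rm dev}$ is injective too, since two boundary points with the same image would have half-neighborhoods with overlapping images in $X$. Thus $M=\Omega_0/\Gamma$, where $\Omega_0={\rm dev}(\widehat M)$ is connected and $\Gamma$ acts freely on it. An orbit in a level set of $t$ cannot accumulate at $\Omega_0$, so $\Omega_0\subset\Omega(\Gamma)$.

We next show that $(X/\Gamma)\setminus E_b$ has finite volume. By (\ref{B}), $\|\Delta v\|_2^2\geq(k-2)\kappa\|\nabla v\|_2^2$ for $v\in C^\infty_0(X/\Gamma)$. As $X/\Gamma$ is complete, the spectrum of $-\Delta$ lies in $\{0\}\cup[(k-2)\kappa,\infty)$. As its volume is infinite, $0$ is not an eigenvalue. So $\int v^2\leq\int|\nabla v|^2$ for compactly supported $v$. Apply Proposition \ref{energy} to $X/\Gamma$. The functions $\theta(1-u_\varepsilon/N_\varepsilon)$ have compact support and bounded energy, and they converge to $\theta$ in $L^2_{\rm loc}$. Hence $\int\theta^2<\infty$, as required.

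The set $\overline E_b\cup M$ is compact, hence closed, in the Hausdorff space $(X\cup\Omega(\Gamma))/\Gamma$. A point of $\Omega(\Gamma)/\Gamma$ outside $M$ would have a neighborhood of infinite volume disjoint from $\overline E_b$. So $\Omega_0=\Omega(\Gamma)$.

The preimage of $(X/\Gamma)\setminus E_b$ in $X$ is closed and has connected, strictly convex boundary. It is therefore connected and convex. Being invariant, it contains the convex hull of $\Lambda(\Gamma)$. Thus the unit neighborhood of the convex core has finite volume. Also $\Gamma$ is finitely generated and linear, so its finite subgroups have bounded order by Selberg's lemma. These two properties form one of Bowditch's equivalent definitions of geometric finiteness \cite{Bow}. By another of them, $(X\cup\Omega(\Gamma))/\Gamma$ has finitely many ends, one for each orbit of parabolic points $p$, and each is modelled on the end of $(\overline X\setminus\{p\})/\Gamma_p$. Since $\Omega(\Gamma)/\Gamma$ is compact, so is $(S\setminus\{p\})/\Gamma_p$. Thus all cusps have full rank.

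Finally let $\K=\mathbb O$. As $\Gamma$ has infinite covolume, Corlette's gap theorem \cite{Cor1} gives $\delta(\Gamma)\leq16$. Apart from countably many parabolic points, every limit point is conical \cite{Bow}. For some integer $C$, a conical point lies in infinitely many of the Carnot-Carath\'eodory balls of radius $Cr_\gamma$ centered at the radial projections of the points $\gamma0$, where $r_\gamma=e^{-\dist(0,\gamma0)}$. Such a ball is covered by $O(r_\gamma^{-8})$ Euclidean balls of radius $r_\gamma^2$. Since $\sum_\gamma r_\gamma^{-8}(r_\gamma^2)^{13}=\sum_\gamma r_\gamma^{18}<\infty$, the set $\Lambda(\Gamma)\subset S^{15}$ has $13$-dimensional Euclidean Hausdorff measure zero. Almost every rotation of a smooth $2$-disc therefore misses it, and $\Omega(\Gamma)$ is simply connected.\qed

\section{The scalar curvature, the mass and the Yamabe invariant}

Write $M=\Omega/\Gamma$ as in Theorem \ref{main}, and $\Lambda=\Lambda(\Gamma)$. Let $g_S$ be the standard metric on $S$. Its scalar curvature $s_S$ is a positive constant, and the Green function $G_S$ of its Yamabe operator $L_S$ has a positive lower bound. Define $|\gamma'|$ by $\gamma^*g_S=|\gamma'|^2g_S$. This factor is a power of the Poisson kernel at $\gamma^{-1}0$. So on compact subsets of $\Omega$ it is comparable to $e^{-\dist(0,\gamma0)}$, and the derivatives of $\log|\gamma'|$ are bounded, uniformly in $\gamma\in\Gamma$. The metrics $g$ in the conformal class of $M$ lift to the metrics $\phi^{4/(Q-2)}g_S$ on $\Omega$ with
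\begin{equation}\label{aut}
|\gamma'|^{\delta_0}\,\phi\circ\gamma=\phi\qquad(\gamma\in\Gamma).
\end{equation}

\subsection{The sign of the scalar curvature}
A \emph{conformal density of dimension $s$} is a nonzero finite positive measure $\mu$ on $S$ with $\gamma^*\mu=|\gamma'|^s\mu$ for $\gamma\in\Gamma$. For nonelementary $\Gamma$, the Patterson-Sullivan theory gives such a density on $\Lambda$ for $s=\delta(\Gamma)$, and shows that there is none for $s<\delta(\Gamma)$ \cite[Chapter 1]{Rob}.

\begin{lem}\label{dens}
If $s_g\geq0$, then $\phi\in L^1(S)$, and the distribution $\mu=L_S\phi$ is a conformal density of dimension $\delta_0$.
\end{lem}

\begin{proof}
By (\ref{aut}) and compactness of $M$, we have $\phi\to\infty$ at $\Lambda$. Let $\chi$ be smooth and concave, with $\chi(s)=s$ for $s\leq1$ and $\chi$ constant for $s\geq2$. Then $\phi_j=j\chi(\phi/j)$ extends smoothly to $S$. It increases to $\phi$ on $\Omega$ and to $\infty$ on $\Lambda$. Since $L_S\phi\geq0$ on $\Omega$ by (\ref{cov}), concavity gives $L_S\phi_j\geq0$. For a fixed $\xi\in\Omega$,
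\[
\phi(\xi)\geq\int_SG_S(\xi,\cdot)L_S\phi_j\geq(\inf G_S)\int_SL_S\phi_j=(\inf G_S)\,s_S\int_S\phi_j .
\]
So $\Lambda$ has measure zero, $\phi_j\to\phi$ in $L^1(S)$, and $\mu$ is a positive measure of mass $s_S\int_S\phi$. Its transformation law follows from (\ref{cov}) and (\ref{aut}).
\end{proof}

\noindent{\it Proof of Theorem \ref{sign}.}
If the Poincar\'e series converges at $\delta_0$, then $\psi=\sum_\gamma(1/\phi)\circ\gamma$ is a smooth positive function on $M$, and $L_g\psi>0$ by (\ref{cov}). So $M$ is scalar positive. This applies when $\delta(\Gamma)<\delta_0$.

If $\delta(\Gamma)=\delta_0$, let $\mu$ be the Patterson-Sullivan measure. As in \cite{Nay,SW}, the function $\int G_S(\cdot,\zeta)\,{\rm d}\mu(\zeta)$ satisfies (\ref{aut}) and is annihilated by $L_S$ on $\Omega$. So $M$ is scalar vanishing. If $\Lambda$ is a point, then $\Gamma$ acts on $\mathscr H$ by isometries of $g_0$, and $M$ is again scalar vanishing.

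Conversely, suppose that $s_g>0$. Let $B\subset\Omega$ be a small ball with disjoint translates. The measure of Lemma \ref{dens} satisfies $\mu(B)>0$ and $\sum_\gamma\int_B|\gamma'|^{\delta_0}{\rm d}\mu\leq\mu(S)$. Hence the Poincar\'e series converges at $\delta_0$. So $\delta(\Gamma)\leq\delta_0$, and equality is excluded by the previous paragraph.

Suppose that $s_g=0$ and that $\Lambda$ is not a point. By the first paragraph, $\delta(\Gamma)\geq\delta_0$. Groups with no limit point or two limit points have exponent $0$, so $\Gamma$ is nonelementary. Lemma \ref{dens} then gives $\delta(\Gamma)\leq\delta_0$.

Finally, the group of a cusp of full rank contains a lattice of $\mathscr H$. This lattice has about $R^Q$ elements of norm at most $R$, and an element of large norm $R$ moves $0$ by $2\log R+O(1)$. So its exponent is $Q/2>\delta_0$. If $\delta(\Gamma)\leq\delta_0$, there are therefore no cusps, and $\Gamma$ is convex cocompact.\qed

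\subsection{The mass}\ 

\noindent{\it Proof of Theorem \ref{mass}.}
As in \cite{SY}, we express the Green function as a sum over the group. Put $K(\xi,\eta)=G_S(\xi,\eta)/(\phi(\xi)\phi(\eta))$ on $\Omega\times\Omega$. By conformal covariance of the Green function, $K$ is $\Gamma$-invariant, $L_gK(\xi,\cdot)=\delta_\xi$, and $K$ is given by (\ref{sing}) in every Heisenberg chart. Since $\delta(\Gamma)<\delta_0$, the series $\sum_\gamma K(\gamma\xi,\eta)$ converges locally smoothly, apart from finitely many singular terms. As $L_g$ is invertible on $M$,
\[
G_g(\xi,\eta)=\sum_{\gamma\in\Gamma}K(\gamma\xi,\eta),\qquad\mathcal A_g(\xi)^{Q-2}=\sum_{\gamma\neq1}K(\gamma\xi,\xi).
\]

Let $C_\xi$ be a Cayley transform sending $\xi$ to $\infty$. After a dilation, $K(\xi,\cdot)^{4/(Q-2)}g=g_0$ in this chart. Then (\ref{sing}) gives
\[
h(\eta)=\frac{G_g(\xi,\eta)}{K(\xi,\eta)}=1+C_Q\sum_{\gamma\neq1}K(\gamma\xi,\xi)\,\|(\gamma\xi)^{-1}\eta\|^{2-Q}.
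\]
The points $\gamma\xi$, $\gamma\neq1$, lie in a bounded subset of $\mathscr H$, since $\Gamma$ acts freely and discontinuously at $\xi$. So $\|(\gamma\xi)^{-1}\eta\|=\|\eta\|+O(1)$ uniformly in $\gamma$, which gives the stated expansion. All terms $K(\gamma\xi,\xi)$ are positive. Hence $A_g$ is smooth and positive unless $\Gamma$ is trivial. By Theorem \ref{main}, $\Gamma$ is trivial exactly when $M$ is the standard sphere.\qed

\subsection{The Yamabe invariant}\ 

\noindent{\it Proof of Corollary \ref{yam}.}
Put $p=2Q/(Q-2)$ and $I(u)=\int_MuL_gu\,{\rm d}V_g$. If $M$ is not scalar positive, then $\lambda(M)\leq0<\lambda(S)$. If it is, we use a version of Aubin's argument for coverings (cf. \cite{AN}). Since constants are extremal on $S$, a suitable multiple $U$ of $1/\phi$ satisfies $L_gU=\lambda(S)U^{p-1}$ and $\int_\Omega U^p{\rm d}V_g=1$. Put $U_\gamma=U\circ\gamma$ and $\psi=\sum_\gamma U_\gamma$. Since $\Gamma$ is not trivial, H\"older's inequality gives
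\[
I(\psi)=\lambda(S)\int_M\psi\sum_\gamma U_\gamma^{p-1}<\lambda(S)\int_M\psi^2\Big(\sum_\gamma U_\gamma^p\Big)^{\frac{p-2}p}\leq\lambda(S)\|\psi\|_p^2 .
\]
Thus $\lambda(M)<\lambda(S)$.

The rest is the usual argument. A partition of unity $\sum\chi_i^2=1$ subordinate to conformal charts gives $\lambda(S)\|v\|_p^2\leq I(v)+C\|v\|_2^2$ on $M$. Take a nonnegative minimizing sequence with $\|u_j\|_p=1$. We may assume that it converges to $u$ weakly in the Folland-Stein space, strongly in $L^2$ and almost everywhere. By the Brezis-Lieb lemma, $\alpha=\|u\|_p$ and $\beta=\lim\|u_j-u\|_p$ satisfy $\alpha^p+\beta^p=1$. Moreover
\[
\lambda(M)=I(u)+\lim I(u_j-u)\geq\lambda(M)\alpha^2+\lambda(S)\beta^2 .
\]
If $\lambda(M)\geq0$, use $\alpha^2+\beta^2\geq1$; if $\lambda(M)<0$, use $\alpha\leq1$. In both cases $\beta=0$, so $u$ is a minimizer. In charts it solves the critical equation for the SubLaplacian of $\mathscr H$. Subelliptic regularity and the strong maximum principle, as in \cite{JL}, show that it is smooth and positive.\qed

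\end{document}
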